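\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\mc}{\mathcal}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\TT}{\intercal}
\newcommand{\str}{\mathrm{str}}
\newcommand{\sml}{\mathrm{sml}}
\newcommand{\psr}{\mathrm{psr}}
\DeclareMathOperator{\tower}{tower}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\cs}{c}

\title{The tower height for popular differences of four-term progressions}
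\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A theorem of Green and Tao states that if $N\ge N_0(\epsilon)$ and $A\subseteq[N]$ has density $\alpha$, then there is some $d\neq0$ with
\[\#\{x: x,x+d,x+2d,x+3d\in A\}\ge(\alpha^4-\epsilon)N.\]
We prove that the least such $N_0(\epsilon)$ is a tower of twos of height $\Theta(1/\epsilon)$. The same is true for every pattern $\{0,a,b,a+b\}$, and for four-term progressions in $\F_p^n$ with $p\ge5$, which answers a question of Fox and Pham. Our upper bound also covers the four-point matrix patterns of Berger, Sah, Sawhney, and Tidor. For three-term progressions the height is known to be $\Theta(\log(1/\epsilon))$, so the fourth point makes the tower exponentially taller.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Popular differences and past results}
A random subset of $[N]$ of density $\alpha$ contains about $\alpha^3N$ three-term progressions with any given small common difference. Green \cite{Gre05} showed that once $N$ is large in terms of $\epsilon$, every set of density $\alpha$ has a \emph{popular} difference $d\neq0$, for which this count is at least $(\alpha^3-\epsilon)N$. Green and Tao \cite{GT10} proved the corresponding statement for four-term progressions (see \cite{Gre07} for $\F_5^n$). Both results had been conjectured by Bergelson, Host, and Kra \cite{BHK05}, and a construction of Ruzsa in the appendix to that paper rules out longer progressions.

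The argument of Green and Tao applies to all patterns $\{0,a,b,a+b\}$, and Sah, Sawhney, and Zhao \cite{SSZ21} showed that up to translation no other pattern of four or more integers has popular differences. Berger, Sah, Sawhney, and Tidor \cite{BSST22} extended the finite field theorem to matrix patterns $\{0,M_1,M_2,M_1+M_2\}$ under a spectral condition on $M_1M_2^{-1}$.

The positive results are all proved by arithmetic regularity, so the thresholds they give are enormous. For three-term progressions the true threshold is known. Fox and Pham \cite{FP21} in $\F_p^n$, and Fox, Pham, and Zhao \cite{FPZ23} in the integers, showed that it is a tower of height $\Theta(\log(1/\epsilon))$. Thus a tower is necessary, but it is much shorter than the tower of height $\epsilon^{-O(1)}$ supplied by the regularity lemma.

For four-term progressions the problem has been open. Fox and Pham \cite{FP19} asked for the growth of the threshold in $\F_5^n$, and in particular whether it is of tower type. They noted that their construction can be adapted to give a tower of height $\Theta(\log(1/\epsilon))$ as a lower bound, while the known proof appeared to give a wowzer-type upper bound. The problem over the integers is posed in \cite[Section~4]{FSSSZ20}.

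\subsection{Our contributions}
We determine the height of the tower up to a constant factor in both settings. It is linear in $1/\epsilon$.

The main point is the lower bound. As in \cite{FP21,FPZ23}, our set is built in levels, each of which uses many random linear frequencies to lower the count for one range of differences. For three-term progressions, a level which lowers the count at one scale must, by convexity, raise it at all finer scales. Later levels have to cancel this surplus, the cost grows geometrically, and only $O(\log(1/\epsilon))$ levels fit. We show that for four points there is a quadratic structure which lowers the count for some differences and \emph{raises it for none} (Proposition~\ref{prop:neutral}). Levels made from this structure do not interfere with each other, and each needs only an $O(\epsilon)$ fraction of the space.

For the upper bound, the usual argument decomposes $f=f_{\str}+f_{\sml}+f_{\psr}$ with $\|f_{\sml}\|_2\le\epsilon$, which takes $\epsilon^{-2}$ rounds of iteration. We prove a stable form of the positivity inequality of \cite{BHK05,GT10}, in which the loss is quadratic in $\|f_{\sml}\|_2$ (Proposition~\ref{prop:stable}). This brings the number of rounds down to $O(1/\epsilon)$. We also prove a counting lemma for which each round costs only a bounded number of exponentials.

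\subsection{Summary of results}
Let $\tower(0)=1$ and $\tower(h+1)=2^{\tower(h)}$, with real arguments rounded down, and let $\log^*N$ be the largest integer $h$ with $\tower(h)\le N$. Fix integers $0<a<b$, and for $A\subseteq[N]$ write
\[P_A(d)=\#\{x: x,\ x+ad,\ x+bd,\ x+(a+b)d\in A\}.\]
Four-term progressions are the case $(a,b)=(1,2)$.

\begin{theorem}\label{thm:main}
Fix $0<a<b$ and $\alpha\in(0,1)$. For all sufficiently large $N$,
\[\min_{\substack{A\subseteq[N]\\|A|\ge\alpha N}}\ \max_{d\neq0}\ P_A(d)=\left(\alpha^4-\Theta\Big(\frac1{\log^*N}\Big)\right)N.\]
\end{theorem}

This follows from the next two results, which also determine how many popular differences can be guaranteed.

\begin{theorem}\label{thm:upper}
There is $C=C(a,b)$ such that the following holds. If $0<\epsilon\le1/2$, $N\ge\tower(C/\epsilon)$, and $A\subseteq[N]$ has $|A|\ge\alpha N$, then at least $N/\tower(C/\epsilon)$ nonzero integers $d$ satisfy $P_A(d)\ge(\alpha^4-\epsilon)N$.
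\end{theorem}

\begin{theorem}\label{thm:lower}
For $\alpha\in(0,1)$ there is $c=c(\alpha,a,b)>0$ such that the following holds. If $N\ge T\ge1/c$, then there is $A\subseteq[N]$ with $|A|\ge\alpha N$ and
\[P_A(d)\le\Big(\alpha^4-\frac c{\log^*T}\Big)N\qquad\text{whenever }|d|\ge N/T.\]
\end{theorem}

To obtain Theorem~\ref{thm:main}, take $\epsilon=C/\log^*N$ and $T=N$. Over finite fields we prove a quantitative form of \cite[Theorem~1.2]{BSST22}, and show that it is sharp for progressions.

\begin{theorem}\label{thm:ff-upper}
Let $p$ be an odd prime and let $M_1,M_2\in\F_p^{k\times k}$. Suppose that $M_1$, $M_2$, and $M_1\pm M_2$ are invertible, and that no two eigenvalues of $M_1M_2^{-1}$ in $\ol{\F}_p$ sum to zero. There is $C=C(p,k)$ such that if $0<\epsilon\le1/2$ and $n\ge\tower(C/\epsilon)$, then every $A\subseteq(\F_p^n)^k$ of density at least $\alpha$ has some $d\neq0$ with
\[\#\{x: x,\ x+M_1d,\ x+M_2d,\ x+(M_1+M_2)d\in A\}\ge(\alpha^4-\epsilon)p^{nk}.\]
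\end{theorem}

\begin{theorem}\label{thm:ff-lower}
For a prime $p\ge5$ and $\alpha\in(0,1)$ there is $c>0$ such that for all large $n$, some $A\subseteq\F_p^n$ of density at least $\alpha$ satisfies
\[\max_{d\neq0}\#\{x: x,x+d,x+2d,x+3d\in A\}\le\Big(\alpha^4-\frac c{\log^*n}\Big)p^n.\]
\end{theorem}

With $p=5$, $k=1$, and $(M_1,M_2)=(1,2)$, these two theorems answer the question of Fox and Pham. We do not prove a lower bound for general matrix patterns.

\subsection{Notation and outline}
Implied constants may depend on the pattern and the field, and in the lower bounds also on $\alpha$. Logarithms are to base $2$. We write $\T=\R/\Z$, $e(\theta)=e^{2\pi i\theta}$, and $\|\theta\|$ for the distance from $\theta$ to $\Z$. For $x\ge2$, the symbol $\Exp(x)$ denotes a quantity bounded by an $O(1)$-fold iterated exponential of $x$. Put
\[q=b+a,\qquad q'=b-a,\qquad(t_0,t_1,t_2,t_3)=(0,a,b,q),\]
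and for a quadruple $\xi=(\xi_0,\dots,\xi_3)$ let $\sigma_k(\xi)=\sum_it_i^k\xi_i$. In any $\Q$-vector space, direct substitution and the Vandermonde determinant give
\begin{equation}\label{eq:relation}
\sigma_0(\xi)=\sigma_1(\xi)=\sigma_2(\xi)=0\iff\xi=(q'\chi,-q\chi,q\chi,-q'\chi)\text{ for some }\chi.
\end{equation}

Sections~\ref{sec:gowers}--\ref{sec:popular} prove Theorem~\ref{thm:upper}. Section~\ref{sec:lower}, which can be read independently, proves Theorem~\ref{thm:lower}. Section~\ref{sec:ff} treats finite fields.

\section{Gowers norms and local quadratic phases}\label{sec:gowers}

The upper bound has three parts. In Section~\ref{sec:regularity} we approximate a function by a combination of local quadratic phases. In Section~\ref{sec:counting} we find a dense set of differences along which products of these phases are either nearly constant or equidistributed. In Section~\ref{sec:popular} we show that the pattern count along these differences is large and stays large under perturbation.

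In these sections $G=\Z/N\Z$ with $N>q$ prime. Recall that
\[\|f\|_{U^3}^8=\E_{x,h_1,h_2,h_3\in G}\,\partial_{h_1}\partial_{h_2}\partial_{h_3}f(x),\qquad\partial_hf(x)=f(x)\ol{f(x+h)},\]
and that $|\E f|\le\|f\|_{U^3}$. For nonempty $U\subseteq G$, let $\E_{d\sim U}$ denote the average over $d=u-u'$ with $u,u'\in U$ independent and uniform, and set
\[\Lambda_U(f)=\E_{x\in G}\E_{d\sim U}\prod_{i=0}^3f(x+t_id).\]

\begin{lemma}\label{lem:vn}
For $f,f'\colon G\to[0,1]$ we have $|\Lambda_U(f)-\Lambda_U(f')|\le4\frac{|G|}{|U|}\|f-f'\|_{U^3}$.
\end{lemma}
\begin{proof}
Since the differences $t_i-t_j$ are invertible, the generalized von Neumann inequality gives $|\E_{x,d\in G}\prod_if_i(x+t_id)|\le\min_i\|f_i\|_{U^3}$ for $1$-bounded $f_i$; see the proof of \cite[Lemma~2.2]{BSST22}. By Parseval, the Fourier coefficients of the density of $u-u'$ have absolute sum $|G|/|U|$. A character of $d$ is a product of characters of $x$ and $x+t_1d$, and multiplying by a character preserves the $U^3$-norm. Now replace $f$ by $f'$ one position at a time.
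\end{proof}

\begin{definition}
A \emph{cell} of rank at most $r$ is an intersection of at most $r$ sets $\{x\in G:\xi x/N\in J\}$, where $\xi\in G\setminus\{0\}$ and $J\subseteq\T$ is an arc. A \emph{local quadratic phase} of rank at most $r$ is a function $1_Be(\phi)$, where $B$ is such a cell and $\phi\colon B\to\T$ has vanishing third difference on every parallelepiped whose eight vertices lie in $B$. A function has \emph{complexity at most $M$} if it equals $\sum_{i=1}^Mc_i\omega_i$, where $|c_i|\le M$ and each $\omega_i$ is a local quadratic phase of rank at most $M$.
\end{definition}

Conjugates and products of local quadratic phases are again local quadratic phases, and ranks add under products. We use the inverse theorem of Green and Tao in the following form. It is \cite[Theorem~2.7]{GT08} combined with the bound $|B(S,\rho)|\ge\rho^{|S|}N$ for the Bohr set $B(S,\rho)=\{x:\|\xi x/N\|<\rho\text{ for all }\xi\in S\}$.

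\begin{theorem}\label{thm:inverse}
There is an absolute constant $C$ such that if $f\colon G\to[-1,1]$ has $\|f\|_{U^3}\ge\delta$, then $|\E f\omega|\ge\exp(-(2/\delta)^C)$ for some local quadratic phase $\omega$ of rank at most $(2/\delta)^C$.
\end{theorem}

\section{A regularity lemma with linear tower height}\label{sec:regularity}

The next statement is the usual strong regularity lemma with its bounds made explicit. The use of polynomial approximation to keep the structured part bounded follows \cite{Gow10}; see also the boosting argument of \cite{TTV09}.

\begin{theorem}\label{thm:regularity}
Let $0<\epsilon\le1/2$ and let $\mc F$ be a function with $2\le\mc F(M)\le\Exp(M)$. For every $f\colon G\to[0,1]$ there are an integer $M$ with $1/\epsilon\le M\le\tower(O(1/\epsilon))$ and a decomposition $f=f_{\str}+f_{\sml}+f_{\psr}$ such that:
\begin{enumerate}
\item $f_{\str}$ has complexity at most $M$;
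\item $\|f_{\sml}\|_2^2\le\epsilon$ and $\|f_{\psr}\|_{U^3}\le1/\mc F(M)$;
\item $f_{\str}$ and $f_{\str}+f_{\sml}$ are $[0,1]$-valued.
\end{enumerate}
\end{theorem}

Fix $f$. By compactness there is a function $h_M$ minimizing $\|f-h\|_2^2$ among $h\colon G\to[0,1]$ of complexity at most $M$. The minimum $\mc E(M)$ lies in $[0,1]$ and is nonincreasing in $M$.

\begin{lemma}\label{lem:weak}
For $M\ge2$ and $0<\delta\le1/2$ there is $M'\in[M,\Exp(M/\delta)]$ with $\|f-h_{M'}\|_{U^3}\le\delta$.
\end{lemma}
\begin{proof}
Suppose that $\|f-h_M\|_{U^3}>\delta$, and let $\kappa=\exp(-(2/\delta)^C)$. After multiplication by a unimodular constant, the phase from Theorem~\ref{thm:inverse} satisfies $\E(f-h_M)\operatorname{Re}\omega\ge\kappa$. Hence $g=h_M+\kappa\operatorname{Re}\omega$ has $\|f-g\|_2^2\le\mc E(M)-\kappa^2$. Truncating $g$ to $[0,1]$ does not increase this distance.

On $[-1,2]$, the truncation map is within $\kappa^2/4$ of a Bernstein polynomial $\Pi$ which has degree $O(\kappa^{-4})$, has coefficients of size $\exp(O(\kappa^{-4}))$, and takes values in $[0,1]$. Expanding $\Pi(g)$ shows that it has complexity at most $M^R$ for some $R=O(\kappa^{-4})$. Therefore $\mc E(M^R)\le\mc E(M)-\kappa^2/2$. We replace $M$ by $M^R$ and repeat, which can happen at most $2\kappa^{-2}$ times.
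\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:regularity}]
Let $M_0=\lceil1/\epsilon\rceil$. Given $M_j$, take $M_j'$ from Lemma~\ref{lem:weak} with $\delta=1/\mc F(M_j)$, and let $M_{j+1}=2M_j'\le\Exp(M_j)$. Some $j\le4/\epsilon$ has $\mc E(M_j)-\mc E(M_{j+1})\le\epsilon/4$. Put $M=M_j$, $h=h_{M_j}$, and $h'=h_{M_j'}$. Since $(h+h')/2$ has complexity at most $M_{j+1}$,
\[\|h-h'\|_2^2=2\|f-h\|_2^2+2\|f-h'\|_2^2-4\Big\|f-\frac{h+h'}2\Big\|_2^2\le4\mc E(M_j)-4\mc E(M_{j+1})\le\epsilon.\]
Take $f_{\str}=h$, $f_{\sml}=h'-h$, and $f_{\psr}=f-h'$.
\end{proof}

\section{Equidistribution and counting}\label{sec:counting}

We now label each phase by its quadratic part, modulo those quadratic parts which fail to equidistribute. The labels determine every average that we need.

\begin{theorem}\label{thm:counting}
Let $M\ge2$, $0<\delta\le1/2$, and $N\ge M^2/\delta$. Let $\omega_1,\dots,\omega_M$ be local quadratic phases of rank at most $M$, and put $\omega_{-i}=\ol{\omega_i}$. There are a $\Q$-vector space $V$, labels $v_i=-v_{-i}\in V$, and a set $U\subseteq\{u\in G:\|u/N\|\le\delta\}$ of density at least $1/\Exp(M/\delta)$ in $G$ with the following property. For $s\le6$, indices $i_1,\dots,i_s$, and integers $m_1,\dots,m_s\in[-q,q]$,
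\[\E_{x\in G}\bigg|\E_{d\sim U}\prod_{\nu=1}^s\omega_{i_\nu}(x+m_\nu d)-1\Big[\sum_\nu m_\nu v_{i_\nu}=\sum_\nu m_\nu^2v_{i_\nu}=0\Big]\prod_{\nu=1}^s\omega_{i_\nu}(x)\bigg|=O(\delta).\]
\end{theorem}

The only exponential sum estimate required is the classical one for bilinear sums.

\begin{lemma}\label{lem:bilinear}
There is an absolute constant $C$ such that the following holds. Let $0<\kappa\le1$, let $I,J$ be intervals of at least $C\kappa^{-2}$ integers, and suppose that $|\E_{m\in I,n\in J}F(m)F'(n)e(\vartheta mn)|\ge\kappa$ for some $1$-bounded $F,F'$. Then $\|Q\vartheta\|\le C\kappa^{-2}/(|I||J|)$ for some integer $1\le Q\le C\kappa^{-2}$.
\end{lemma}
\begin{proof}
Let $Y=\kappa^2|I||J|/C$. By Dirichlet's theorem, $\vartheta$ is within $1/(QY)$ of a reduced fraction with denominator $Q\le Y$. As $m$ runs over an interval of length $Q/2$, the points $\vartheta m$ are $1/(2Q)$-separated in $\T$. Cauchy--Schwarz and the large sieve inequality give
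\[\kappa^2=O\bigg(\frac{(1+|I|/Q)(|J|+Q)}{|I||J|}\bigg)=O\bigg(\frac{\kappa^2}C+\frac1Q\bigg).\]
For large $C$ this forces $Q\le C\kappa^{-2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counting}]
\emph{Step 1: coordinates.} Let $S$ consist of $1$ and the frequencies defining the cells, and let $\rho=\delta/M^2$. Call $x$ \emph{interior} if, for each defining pair $(\xi,J)$, the point $\xi x/N$ is at distance more than $\rho$ from the ends of $J$. As $N$ is prime, all but $O(\delta N)$ points are interior. For interior $x$, each cell either contains $x+B(S,\rho)$ or is disjoint from it.

A Bohr set of rank $r$ and radius $\rho'<1/2$ contains a proper symmetric progression of rank at most $r$ and size at least $(\rho'/r)^rN$ \cite[Proposition~4.23]{TV06}. So there are $r\le M^2+1$, a box $\mc B=\prod_{j\le r}[-L_j,L_j]\subseteq\Z^r$ with integers $L_j\ge1$, and a homomorphism $\pi\colon\Z^r\to G$ injective on $\mc B$, such that
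\[\pi(\mc B)\subseteq B(S,\rho/(2q)),\qquad|\mc B|\ge N/\Exp(M/\delta).\]
Write $\lambda\mc B$ for the box with sides dilated by $\lambda$.

The second difference of a locally quadratic function in two given directions takes the same value wherever it is defined. Let $H_i$ be a real symmetric matrix lifting these values for $\omega_i$ and the directions $\pi(e_j),\pi(e_k)$, with $H_i=0$ if $\omega_i$ vanishes at all interior points. A function on a box with vanishing second differences is affine. Hence for each interior $x_0$ there is $\gamma_i(x_0)\in\T^r$ with
\[\omega_i(x_0+\pi(n))=\omega_i(x_0)\,e\big(\gamma_i(x_0)\cdot n+\tfrac12n^\TT H_in\big)\qquad(n\in2q\mc B).\]
We take $H_{-i}=-H_i$ and $\gamma_{-i}=-\gamma_i$. For $c\in\Z^M$ put $H(c)=\sum_ic_iH_i$, and call $c$ \emph{small} if $\|c\|_1\le6q^2$. There are $M^{O(1)}$ small vectors. With the convention $e_{-i}=-e_i$, they include $c'=\sum_\nu m_\nu e_{i_\nu}$ and $c''=\sum_\nu m_\nu^2e_{i_\nu}$. If $x_0$ is interior, $n\in2\mc B$, $z\in\mc B$, and $x=x_0+\pi(n)$, then
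\begin{equation}\label{eq:taylor}
\prod_\nu\omega_{i_\nu}(x+m_\nu\pi(z))=e\Big(\sum_\nu m_\nu\gamma_{i_\nu}(x_0)\cdot z+n^\TT H(c')z+\tfrac12z^\TT H(c'')z\Big)\prod_\nu\omega_{i_\nu}(x).
\end{equation}

Let $X$ be a maximal set of interior points for which the sets $x_0+\pi(\mc B)$ are disjoint. Every interior point lies in $X+\pi(2\mc B)$, and $D:=M(|X|+r+1)\le\Exp(M/\delta)$. Set $R=M^{C_1}D$ for a large integer constant $C_1$. It is important that $X$ and $R$ are fixed before the next step.

\smallskip
\emph{Step 2: the labels.} Call a matrix $H$ \emph{$K$-rational} if there is an integer $1\le Q\le K$, its denominator, such that
\[\|QH_{jk}\|\le\frac K{L_jL_k}\qquad\text{whenever }L_j,L_k>K.\]
This property weakens as $K$ grows. We claim that there are an integer $K\in[M^4/\delta,\Exp(M/\delta)]$ and a subspace $W\le\Q^M$ such that, for small $c$,
\begin{equation}\label{eq:dichotomy}
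c\in W\implies H(c)\text{ is $K$-rational},\qquad c\notin W\implies H(c)\text{ is not $K^R$-rational}.
\end{equation}
Start with $W=0$ and $K=\lceil M^4/\delta\rceil$. If some small $c$ violates the second implication, adjoin it to $W$. Then $W$ has a basis of small vectors whose matrices are $K^R$-rational. By Cramer's rule, each small vector in $W$ has a positive integer multiple which is an integer combination of this basis, with the multiplier and all coefficients at most $(6q^2)^M$ in size. Multiplying denominators shows that its matrix is $M(6q^2K^R)^M$-rational. Replace $K$ by this number and repeat. There are at most $M$ repetitions, which proves the claim.

Let $V=\Q^M/W$, and let $v_i$ be the image of $e_i$.

\smallskip
\emph{Step 3: the differences.} Let $Q$ be twice the product of the denominators of $H(c)$ over small $c\in W$, so that $Q\le K^{M^{O(1)}}$. Put
\[\mc Z=\{z\in(Q\Z)^r:0\le z_j\le L_j/K^2\text{ for all }j\}.\]
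Consider the $\T$-valued linear forms $\gamma_i(x_0)\cdot z$ and $(H_iz)_j$, for $i\in[M]$, $x_0\in X$, and $j\in[r]$. There are at most $D$ of them. By pigeonhole, there is $\mc U\subseteq\mc Z$ with $|\mc U|\ge K^{-2D}|\mc Z|$ on which each varies by at most $K^{-2}$. Let $U=\pi(\mc U)$. It has the required density because $|\mc Z|\ge|\mc B|/(3QK^2)^r$, and its elements satisfy $\|u/N\|\le\delta$ because $1\in S$.

For small $c\notin W$ and $1$-bounded $F,F'$, we claim that
\begin{equation}\label{eq:minor}
\big|\E_{u,u'\in\mc U}F(u)F'(u')e(u^\TT H(c)u')\big|\le\delta.
\end{equation}
If not, absorb $1_{\mc U}$ into $F$ and $F'$ to get an average over $\mc Z^2$ of size at least $\kappa=K^{-4D-1}$. If $C_1$ is large, then $Q^2K^4(C\kappa^{-2})^{r^2}\le K^R$. Given $j,k$ with $L_j,L_k>K^R$, fix all coordinates except $u_j$ and $u'_k$ so that the average is still at least $\kappa$. Lemma~\ref{lem:bilinear} gives $Q_{jk}\le C\kappa^{-2}$ with
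\[\|Q_{jk}Q^2H(c)_{jk}\|\le C\kappa^{-2}Q^2K^4/(L_jL_k).\]
Then $H(c)$ is $K^R$-rational with denominator $Q^2\prod_{j,k}Q_{jk}$, contradicting \eqref{eq:dichotomy}.

\smallskip
\emph{Step 4: the count.} Write $z=u-u'$ with $u,u'\in\mc U$. The non-interior points contribute $O(\delta)$ throughout.

Suppose that $c',c''\in W$. For interior $x$, use \eqref{eq:taylor} with $x_0\in X$. The first term of the phase is $O(K^{-2})$ modulo $1$. If $L_j\le K$, then $z_j=0$ and $\|n_j(H(c')z)_j\|=O(1/K)$. If $L_j,L_k>K$, then $K$-rationality and $Q\mid z_k$ give
\[\|n_jH(c')_{jk}z_k\|\le\frac{K|n_jz_k|}{L_jL_k}\le\frac2K,\qquad\big\|\tfrac12z_jH(c'')_{jk}z_k\big\|\le\frac{K|z_jz_k|}{L_jL_k}\le\frac1K.\]
So the whole phase is $O(M^4/K)=O(\delta)$ modulo $1$, as required.

Suppose that $c''\notin W$. Use \eqref{eq:taylor} with $x_0=x$ and $n=0$. The only term involving both $u$ and $u'$ is $-u^\TT H(c'')u'$, so the average over $d$ has size at most $\delta$ by \eqref{eq:minor}.

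Finally suppose that $c'\notin W$. Sample $x$ as $x_0+\pi(n)$ with $x_0\in G$ and $n\in\mc U$ uniform. For interior $x_0$, express the absolute value as multiplication by a unimodular function of $n$, and then fix $u'$. The only term in \eqref{eq:taylor} involving both $n$ and $u$ is $n^\TT H(c')u$, so \eqref{eq:minor} applies again.
\end{proof}

\section{Popular differences for four-point patterns}\label{sec:popular}

The count for a structured function exceeds the random bound by a sum of squares. We show that this same sum of squares controls the first-order effect of a perturbation.

\begin{proposition}\label{prop:stable}
There is a constant $C$ such that the following holds. Let $h\colon G\to[0,1]$ have complexity at most $M$, where $M\ge2$ and $N\ge M^C$. There is $U\subseteq\{u:\|u/N\|\le1/M\}$ of density at least $1/\Exp(M)$ in $G$ such that every $f\colon G\to[0,1]$ satisfies
\[\Lambda_U(f)\ge(\E f)^4-O\big(\|f-h\|_2^2+1/M\big).\]
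\end{proposition}
\begin{proof}
Averaging $h$ with its conjugate, write $h=\sum_{1\le|i|\le M}c_i\omega_i$ with $c_{-i}=\ol{c_i}$. Apply Theorem~\ref{thm:counting} with $\delta=M^{2-C}$. For $\chi\in V$ put $h_\chi=\sum_{i:v_i=\chi}c_i\omega_i$. Then $h=\sum_\chi h_\chi$ and $h_{-\chi}=\ol{h_\chi}$. At most $2M$ of these functions are nonzero, and each is bounded by $2M^2$.

Write $\approx$ for equality up to an error of $L^1$-norm $M^{O(1)}\delta$. Such errors are at most $1/M$ if $C$ is large. Taking all $m_\nu=1$ in Theorem~\ref{thm:counting} gives, for $s\le6$,
\begin{equation}\label{eq:orthogonal}
\E\,h_{\chi_1}\cdots h_{\chi_s}\approx0\qquad\text{if }\chi_1+\dots+\chi_s\neq0.
\end{equation}
It also gives $\E_{d\sim U}(h\ol{\omega_i})(x+d)\approx(h_\chi\ol{\omega_i})(x)$ when $v_i=\chi$. The left side is $1$-bounded, and $h_\chi$ is supported on the union of the cells of these $\omega_i$. Hence
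\begin{equation}\label{eq:bounded}
\max(|h_\chi|-1,0)\approx0.
\end{equation}

Define $\mc D_i(x)=\E_{d\sim U}\prod_{j\neq i}h(x+(t_j-t_i)d)$, and expand each factor as $\sum_{\chi_j}h_{\chi_j}$. By Theorem~\ref{thm:counting}, the terms which survive have
\[\sum_{j\neq i}(t_j-t_i)\chi_j=\sum_{j\neq i}(t_j-t_i)^2\chi_j=0.\]
On setting $\chi_i=-\sum_{j\neq i}\chi_j$, this becomes the system in \eqref{eq:relation}. Thus $\mc D_i\approx h_0^3+\mc D_i'$, where
\[\mc D_0'=\mc D_3'=\sum_{\chi\neq0}h_{q'\chi}|h_{q\chi}|^2,\qquad\mc D_1'=\mc D_2'=\sum_{\chi\neq0}h_{q\chi}|h_{q'\chi}|^2.\]
Let $\Sigma=\sum_{\chi\neq0}\E|h_{q'\chi}|^2|h_{q\chi}|^2$. By \eqref{eq:orthogonal},
\[\Lambda_U(h)=\E\,h\mc D_0\approx\E h_0^4+\Sigma,\qquad\|\mc D_0'\|_2^2\approx\sum_{\chi\neq0}\E|h_{q'\chi}|^2|h_{q\chi}|^4.\]
By \eqref{eq:bounded} we get $\|\mc D_0'\|_2^2\le\Sigma+1/M$, and the same bound holds for each $\mc D_i'$.

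Now put $g=f-h$ and $\beta=\|g\|_2^2+1/M$, and expand $\Lambda_U(h+g)$. By Cauchy--Schwarz in $x$, each term with at least two copies of $g$ has size at most $\|g\|_2^2$. The terms with one copy are $\E\,g\mc D_i$. Therefore
\[\Lambda_U(f)\ge\E[h_0^4+4h_0^3g]+\Sigma-4\|g\|_2\sqrt{\Sigma+1/M}-O(\beta)\ge\E[h_0^4+4h_0^3g]-O(\beta),\]
where we used $4xy\le4x^2+y^2$. By \eqref{eq:bounded}, the last expectation is $\E(h_0+g)^4+O(\beta)$. Finally $\E(h_0+g)^4\ge(\E h_0+\E g)^4$, and $\E h_0+\E g\approx\E f$ by \eqref{eq:orthogonal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
It suffices to obtain $O(\epsilon)$ in place of $\epsilon$. By the prime number theorem with its classical error term, $[N,(1+\epsilon)N]$ contains a prime. So we may assume that $N$ is prime, and view $f=1_A$ as a function on $G$.

Choose $\mc F(M)\le\Exp(M)$ so that the set in Proposition~\ref{prop:stable} always has density at least $M/\mc F(M)$. Apply Theorem~\ref{thm:regularity}, and then apply Proposition~\ref{prop:stable} with $h=f_{\str}$ to the function $f_{\str}+f_{\sml}$. Lemma~\ref{lem:vn} and $|\E f_{\psr}|\le\epsilon$ give
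\[\Lambda_U(f)\ge\Lambda_U(f_{\str}+f_{\sml})-4/M\ge\alpha^4-O(\epsilon).\]
The pattern density for each $d$ is at most $1$, so with probability at least $\epsilon$ the difference $d\sim U$ has pattern density at least $\Lambda_U(f)-\epsilon$. Each $d$ has probability at most $1/|U|$. Hence there are at least $\epsilon|U|\ge N/\tower(O(1/\epsilon))$ such $d$, and we may discard $d=0$. Each is represented by an integer with $|d|\le2\epsilon N$, so only $O(\epsilon N)$ of its patterns wrap around modulo $N$.
\end{proof}

\section{A set without popular differences}\label{sec:lower}

We now prove Theorem~\ref{thm:lower}. Dividing $a$ and $b$ by a common factor only enlarges the family of patterns, so we assume $\gcd(a,b)=1$. Since $P_A(-d)=P_A(d)$, we consider only $d>0$.

Locally, our set will have density $\alpha+g(\beta x,x^2\theta)$, and its pattern count will be a function of $v=\beta d$ and $w=d^2\theta$. We first choose $g$ so that the count, averaged over $w$, is at most $\alpha^4$ for every $v$. This is not enough, because an adversary can choose $d$ to make $w$ favorable in many places at once. So we add corrections which remove the dependence on $w$ exactly. We then place copies of the result at many scales.

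\subsection{Initial construction}
The corrections need rational frequencies, so we work with the compact group $\mathbb S=\operatorname{Hom}(\Q,\T)$. Write $\xi y\in\T$ for the value of $y\in\mathbb S$ at $\xi\in\Q$. If $y$ is Haar random and $\xi\neq0$, then $\xi y$ is uniform on $\T$.

\begin{definition}
A \emph{wave} is a real-valued function on $\T\times\mathbb S$ of the form
\[g(u,y)=\sum_{l\in\Z}\sum_{\xi\in\Q\setminus\{0\}}\wh g(l,\xi)e(lu+\xi y),\qquad\|\wh g\|_1<\infty.\]
Its \emph{profile} is
\[\Delta_g(v,w)=\E_{u,y,z}\prod_{i=0}^3\big(\alpha+g(u+t_iv,\ y+t_iz+t_i^2w)\big)-\alpha^4.\]
\end{definition}

With $F=\alpha+g$, expanding gives
\begin{equation}\label{eq:profile}
\Delta_g(v,w)=\sum_{\substack{\mathbf l\in\Z^4,\ \xi\in\Q^4\setminus\{0\}\\\sigma_0(\mathbf l)=\sigma_0(\xi)=\sigma_1(\xi)=0}}e\big(\sigma_1(\mathbf l)v+\sigma_2(\xi)w\big)\prod_{i=0}^3\wh F(l_i,\xi_i).
\end{equation}
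Since $t_{3-i}=q-t_i$, reversing $\mathbf l$ and $\xi$ negates $\sigma_1(\mathbf l)$ and preserves $\sigma_2(\xi)$. So every profile is even in $v$.

Call a term of \eqref{eq:profile} \emph{quartic} if all $\xi_i$ are nonzero, and \emph{cubic} otherwise. In a cubic term, $\xi$ or its reversal is a multiple of
\begin{equation}\label{eq:triples}
(q',-b,a,0)\qquad\text{or}\qquad(b,-q,0,a).
\end{equation}
The entries of each of these vectors have distinct absolute values, except that the first is $(1,-2,1,0)$ when $(a,b)=(1,2)$.

Put $\phi_{l,m}(v,w)=\cos(2\pi lv)\cos(2\pi mw)$. A \emph{remainder} is a real series $E=\sum\kappa_{l,m}\phi_{l,m}$ over integers $l\ge0$ and rationals $m>0$, and its \emph{size} is $[E]=\sum|\kappa_{l,m}|^{1/4}$.

Our first wave modulates two quadratic phases whose frequencies are related by \eqref{eq:relation}. This idea is due to Gowers \cite{Gow20}, who used it to build uniform sets with few four-term progressions; see also \cite{DTZ23}. We need the additional property that $\psi$ below is nonnegative everywhere.

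\begin{lemma}\label{lem:initial}
There is a smooth $\psi\colon\T\to[0,\infty)$, not identically zero, such that for each $\eta>0$ some wave $g$ has $\|\wh g\|_1=O(\eta)$ and $\Delta_g(v,w)=-2\eta^4\psi(v)+E(v,w)$, where $E$ is a remainder of size $O(\eta)$.
\end{lemma}
\begin{proof}
Let $\tau=1/(10q^2)$, and let $\varphi\ge0$ be smooth and supported in $[-\tau/10,\tau/10]$, with $\varphi(0)>0$. Put
\begin{gather*}
\mathsf A(u)=\varphi(u)-\varphi(u-q\tau),\qquad\mathsf B(u)=\varphi(u-a\tau)+\varphi(u-b\tau),\\
\psi(v)=-\int_\T\mathsf A(u)\mathsf B(u+av)\mathsf B(u+bv)\mathsf A(u+qv)\,du.
\end{gather*}
If the integrand were positive, then $u$ and $u+qv$ would lie in the same bump of $\mathsf A$, so $\|qv\|\le\tau/5$. Then $u+av$ would be within $\tau/2$ of $\{0,q\tau\}+q^{-1}\Z$. But $a\tau$ and $b\tau$ are at distance at least $\tau$ from this set, so $\mathsf B(u+av)=0$, a contradiction. Thus $\psi\ge0$. The integrand is negative at $(u,v)=(0,\tau)$, so $\psi(\tau)>0$.

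Now let
\[g(u,y)=2\eta\big(\mathsf A(u)\cos(2\pi q'y)+\mathsf B(u)\cos(2\pi qy)\big).\]
Only two absolute values of $\xi_i\neq0$ occur, and their ratio is $3$ when $(a,b)=(1,2)$. So there are no cubic terms. By \eqref{eq:relation}, the terms with $\sigma_2(\xi)=0$ have $\xi=\pm(q',-q,q,-q')$, and they sum to $-2\eta^4\psi(v)$. The rest is $\eta^4$ times a fixed function, which is smooth in $v$ and has finitely many frequencies in $w$, all nonzero. It is even in $v$, and it is even in $w$ because $g(u,-y)=g(u,y)$. Its coefficients decay faster than any power of $l$, so the rest is a remainder of size $O(\eta)$.
\end{proof}

\subsection{Removing the remainder}
A cubic term can be given either sign, and at small amplitude it dominates the quartic terms that come with it. We must make sure that none of those quartic terms has $w$-frequency zero, since we would be unable to remove it afterwards.

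\begin{lemma}\label{lem:corrector}
For every integer $l\ge0$, rational $m>0$, and $\kappa\in[-1,1]$, there is a wave $g$ with $\|\wh g\|_1=O(|\kappa|^{1/3})$ such that $\Delta_g-\kappa\phi_{l,m}$ is a remainder with $O(1)$ coefficients, each $O(|\kappa|^{4/3})$.
\end{lemma}
\begin{proof}
Let $\zeta$ be the first vector in \eqref{eq:triples}, unless $(a,b)=(1,3)$, in which case let it be the second, $(3,-4,0,1)$. No two nonzero entries of $\zeta$ have ratio $\pm q/q'$. In the exceptional case this holds because $q/q'=2$. Otherwise, $a/q'$ and $b/q'$ are less than $q/q'$, the equation $b/a=q/q'$ has no rational solution, and $q'/a=q/q'$ only when $b=3a$.

By \eqref{eq:relation} we have $\sigma_2(\zeta)\neq0$, so we can rescale $\zeta$ to have $\sigma_2(\zeta)=m$. As $\gcd(a,b)=1$, there is $\mathbf n\in\Z^4$, vanishing where $\zeta$ does, with $\sigma_0(\mathbf n)=0$ and $\sigma_1(\mathbf n)=l$. For real $s$, let
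\[g(u,y)=2s\sum_{i:\zeta_i\neq0}\cos2\pi(n_iu+\zeta_iy).\]

We first compute the cubic terms. Suppose that $(a,b)\neq(1,2)$. Then a cubic term uses all three absolute values of the nonzero $\zeta_i$. The sets $\{q',a,b\}$ and $\{a,b,q\}$ are not proportional, since that would force $b^2=ab+a^2$. So $(\mathbf l,\xi)$ is $\pm(\mathbf n,\zeta)$ or its reversal, and the cubic terms sum to $4\alpha s^3\phi_{l,m}$. If $(a,b)=(1,2)$, then $\xi$ is again $\pm\zeta$ or its reversal. Now $\zeta_0=\zeta_2$, and the condition $\sigma_0(\mathbf l)=0$ also permits $n_0$ and $n_2$ to be exchanged, which negates $\sigma_1(\mathbf l)$. The cubic terms sum to $8\alpha s^3\phi_{l,m}$ if $n_0\neq n_2$, and to $16\alpha s^3\phi_{l,m}$ if $n_0=n_2$. In each case we can choose $s=O(|\kappa|^{1/3})$ to make the sum $\kappa\phi_{l,m}$.

There are $O(1)$ quartic terms, with coefficients $O(s^4)$. By \eqref{eq:relation} and the choice of $\zeta$, each has $\sigma_2(\xi)\neq0$. The profile is even in $v$, and hence in $w$ because $g(-u,-y)=g(u,y)$. So the quartic terms form a remainder.
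\end{proof}

\begin{proposition}\label{prop:neutral}
There is $\eta_0>0$ such that for each $0<\eta\le\eta_0$ there are waves $g_1,g_2,\dots$ and weights $\mu_s\ge0$ with $\sum_s\mu_s=1$, $\sum_s\|\wh g_s\|_1=O(\eta)$, and
\[\sum_s\mu_s\Delta_{g_s}(v,w)=-\eta^4\psi(v)\qquad\text{for all }v,w.\]
\end{proposition}
\begin{proof}
Begin with the wave of Lemma~\ref{lem:initial}, with weight $1$, and call its remainder $E_0$. Suppose that the weighted sum of the profiles chosen so far is $-2\eta^4\psi+E_n$. For each nonzero term $\kappa\phi_{l,m}$ of $E_n$, put $\mu=|\kappa|^{1/4}$, apply Lemma~\ref{lem:corrector} with coefficient $-\kappa/\mu$, and add the resulting wave $g$ with weight $\mu$. We have $\|\wh g\|_1=O(\mu)$, and the term $\kappa\phi_{l,m}$ is replaced by $O(1)$ terms with coefficients $O(\mu^5)$. These weights sum to $[E_n]$, so for small $\eta_0$ the new remainder satisfies
\[[E_{n+1}]=O\Big(\sum\mu^{5/4}\Big)=O\big([E_n]^{5/4}\big)\le[E_n]/2.\]
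Hence $E_n\to0$ uniformly, and the weights and norms of all the added waves sum to $O(\eta)$. Halve every weight, and give the unused weight to the zero wave.
\end{proof}

We decrease $\eta_0$ so that $\sum_s\|\wh g_s\|_1\le\min(\alpha,1-\alpha)$ always holds.

\subsection{Passing to the integers}
A \emph{block} is an interval $I\subseteq[N]$ of $L_I$ integers, together with an \emph{amplitude} $\eta_I\le\eta_0$ and a \emph{wavelength} $D_I\in[1,L_I]$. Apply Proposition~\ref{prop:neutral} with $\eta=\eta_I$, and partition $I$ into intervals $I_s$, called \emph{tiles}, with $\big||I_s|-\mu_sL_I\big|\le1$. Choose $\beta_I\in[0,1/D_I]$ and $\theta_I\in\mathbb S$ independently and uniformly at random. Given $M$ disjoint blocks with independent parameters, define $f\colon[N]\to[0,1]$ by
\[f(x)=\alpha+g_s(\beta_Ix,\ x^2\theta_I)\qquad(x\in I_s),\]
with $f=\alpha$ outside the blocks. Extend $f$ by zero to $\Z$, and let $P_f(d)=\sum_x\prod_if(x+t_id)$.

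\begin{proposition}\label{prop:blocks}
There are random variables $X_I,Y\ge0$ such that $|\sum_xf(x)-\alpha N|\le Y$ and, for all $1\le d\le N/q$,
\begin{equation}\label{eq:blocks}
P_f(d)\le\alpha^4(N-qd)-\sum_{I:L_I>d}\eta_I^4L_I\psi(\beta_Id)+\sum_{I:L_I>d}\eta_I^2X_IL_I^{1/4}(d+D_I)^{3/4}+Y.
\end{equation}
Here $X_I$ depends only on $(\beta_I,\theta_I)$, and $\E X_I=O(1)$. The variable $Y$ is a sum of nonnegative variables each depending on at most four blocks, and $\E Y=O(M^4\sqrt{N\log N})$.
\end{proposition}
\begin{proof}
Write $f$ as the sum of $\alpha1_{[N]}$ and the functions $\wh g_s(l,\xi)1_{I_s}(x)e(l\beta_Ix+x^2\xi\theta_I)$, and expand $P_f(d)$. Each term is a coefficient times a quadratic exponential sum over an interval $J\subseteq[N]$. The term which uses no block equals $\alpha^4(N-qd)$. Call any other term \emph{balanced} if, for each block, the frequencies $\xi$ taken from that block sum to zero.

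\smallskip
\emph{Unbalanced terms.} In such a term the coefficient $\vartheta$ of $x^2$ is uniform on $\T$ and does not depend on $d$. Let $W(\vartheta)$ be the supremum of $|\sum_{x\in J}e(\vartheta x^2+\gamma x)|$ over all $\gamma$ and all intervals $J\subseteq[N]$. Weyl differencing gives
\[W(\vartheta)^2\le N+2\sum_{k=1}^N\min(N,\|2k\vartheta\|^{-1}),\]
so $\E W(\vartheta)=O(\sqrt{N\log N})$. The coefficients have absolute sum $O(M^4)$. The same argument applies to the terms of $\sum_xf(x)-\alpha N$. We let $Y$ be the sum of all the resulting bounds.

\smallskip
\emph{Balanced terms.} Each block appearing in such a term appears at least twice, so it has length greater than $d$. Fix a block $I$ with $L_I>d$, and drop the subscript $I$. Only $O(1)$ blocks of length greater than $d$ lie within distance $qd$ of $I$. So the balanced terms which use $I$ and have $J\neq\emptyset$ have coefficients of absolute sum $O(\eta^2)$, as do all the balanced terms using $I$ alone. If a term uses two different tiles, then $|J|=O(d)$. If it uses only the tile $I_s$, then $J$ differs from $I_s$ in $O(d)$ elements. Up to a total error $O(\eta^2d)=O(\eta^2L^{1/4}d^{3/4})$, we may therefore keep only the terms using one tile, and sum each over that whole tile. Their phases are
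\[\big(\sigma_0(\mathbf l)\beta+2d\sigma_1(\xi)\theta\big)x+\sigma_1(\mathbf l)\beta d+d^2\sigma_2(\xi)\theta.\]
By \eqref{eq:profile} and Proposition~\ref{prop:neutral}, the terms with $\sigma_0(\mathbf l)=\sigma_1(\xi)=0$ sum to
\[\sum_s|I_s|\Delta_{g_s}(\beta d,d^2\theta)=-\eta^4L\psi(\beta d)+O(\eta^2).\]

Each remaining sum is at most $Z(d)=\min(L,\|n\beta+2d\lambda\theta\|^{-1})$ in size, where $(n,\lambda)=(\sigma_0(\mathbf l),\sigma_1(\xi))$ is nonzero. It suffices to show that
\[\E\max_{1\le d<L}\frac{Z(d)}{L^{1/4}(d+D)^{3/4}}=O(1)\]
uniformly in $(n,\lambda)$. If $\lambda\neq0$, then a union bound gives $\mathbb P[\max_{d\le k}Z(d)>t]\le2k/t$. So $\E\max_{d\le k}Z(d)=O(k\log(4L/k))$ for $k\le2L$, and summing over dyadic ranges $k/2<d\le k$ gives the claim. If $\lambda=0$, then $n\beta$ has density at most $2D$ on $\T$. So $\E Z=O(D\log(2L/D))=O(L^{1/4}D^{3/4})$.
\end{proof}

\subsection{Finishing the construction}
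Blocks of length $L$ and wavelength $D$ lower the count for $D\le d<L$, apart from an error which matters only when $d$ is comparable to $L$. We use $K$ different lengths at each scale, so that $K$ gains are set against $O(1)$ errors.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $K$ be a large constant, let $T$ be large in terms of $K$, and let $o(1)$ refer to $T\to\infty$. Put $\ell=\log^*T$ and $\rho=1/(6K\ell)$. Define
\[T_0=T,\qquad T_{j+1}=\lceil(\log T_j)^2\rceil,\]
and let $h$ be the first index with $T_{h+1}\le\ell^{1/10}$. Two steps of this recursion shrink a large number by more than one logarithm does, so $1\le h\le3\ell$. Let $D_0=N/T$, and let $D_j=N/T_j^{20}$ for $1\le j\le h$. Then $1\le D_0\le\dots\le D_h\le N/\ell^2$.

We use the following families of blocks, called \emph{levels}.
\begin{itemize}
\item For $j\in[h]$ and $k\in[K]$, level $(j,k)$ has $2^kT_j$ blocks of length $L_{j,k}=\lfloor\rho N/(2^kT_j)\rfloor$, amplitude $\eta_0$, and wavelength $D_{j-1}$.
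\item The top level has $T_{h+1}$ blocks of length $L_*=\lfloor N/(2T_{h+1})\rfloor$, amplitude $\eta_*=\ell^{-1/5}$, and wavelength $D_h$.
\end{itemize}
The total length is at most $hK\rho N+N/2\le N$, so the blocks fit disjointly in $[N]$. There are $O(2^K\log^2N)$ of them. For $j\le h$ we have $\ell<T_j^{10}$, and hence
\begin{equation}\label{eq:lengths}
L_{j,k}\ge N/T_j^{12}=T_j^8D_j.
\end{equation}

\smallskip
\emph{Choosing the parameters.} Let $c_0=\frac18\int\psi$. For $d\ge D_I$, the number $\beta_Id$ is uniform on an interval of length at least $1$, so $\E\psi(\beta_Id)\ge4c_0$. Choose a constant $C_0$ with $\mathbb P[X_I>C_0]\le\min(1/2,c_0/\|\psi\|_\infty)$, and condition each block on $X_I\le C_0$. The blocks remain independent, we still have $\E\psi(\beta_Id)\ge3c_0$, and $\E Y$ grows by a factor of at most $16$. In particular $Y\le N^{2/3}$ with probability $1-o(1)$.

Consider a level with wavelength $D_{j-1}$, where $1\le j\le h+1$. It has at least $(\log T_{j-1})^2$ blocks. We claim that with probability at least $1-1/T_{j-1}$,
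\begin{equation}\label{eq:gain}
\text{the average of $\psi(\beta_Id)$ over its blocks is at least $c_0$ for all }d\in[D_{j-1},N].
\end{equation}
Indeed, this average is $O(1/D_{j-1})$-Lipschitz in $d$, so it suffices that it be at least $2c_0$ on a net of $O(T_{j-1}^{20})$ points. By Hoeffding's inequality, each point fails with probability $\exp(-\Omega(\log^2T_{j-1}))$. This proves the claim. The failure probabilities of all levels sum to $o(1)$, so we can fix parameters for which $Y\le N^{2/3}$ and \eqref{eq:gain} holds on every level.

\smallskip
\emph{The errors.} The numbers $2^kT_j$ differ pairwise by factors of at least $2$. By \eqref{eq:lengths}, the levels $(j,k)$ therefore contribute at most
\[C_0\rho N\sum_{(j,k):L_{j,k}>d}\big((d/L_{j,k})^{3/4}+T_j^{-6}\big)\le C_1\rho N\]
to the second sum in \eqref{eq:blocks}, where $C_1$ does not depend on $K$. Since $\eta_*T_{h+1}^{3/4}\le\ell^{-1/8}$, the top level contributes at most
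\begin{equation}\label{eq:top}
C_0\ell^{-1/8}\eta_*N^{1/4}(d+D_h)^{3/4}.
\end{equation}

\smallskip
\emph{The count.} We show that $P_f(d)\le(\alpha^4-\rho)N$ for all $d\ge D_0$. This is trivial for $d>N/q$. Otherwise we use \eqref{eq:blocks}, in which any terms of the first sum may be dropped because $\psi\ge0$.

Suppose that $D_{j-1}\le d<D_j$ with $j\in[h]$. By \eqref{eq:lengths} and \eqref{eq:gain}, the levels $(j,1),\dots,(j,K)$ contribute at least $Kc_0\eta_0^4\rho N/2$ to the first sum. Both \eqref{eq:top} and $Y$ are $o(\rho N)$. So the bound holds if $K$ is chosen with $Kc_0\eta_0^4/2\ge C_1+2$.

Suppose that $D_h\le d<L_*$. The top level contributes $\Omega(\eta_*^4N)$ to the first sum, and we also gain $\alpha^4qd$ from the main term. By the weighted AM--GM inequality, \eqref{eq:top} is $o(\eta_*^4N+d)$. Since $\rho=o(\eta_*^4)$, the bound holds.

Finally suppose that $d\ge L_*$. Both sums are empty, and the gain $\alpha^4qd=\Omega(\ell^{-1/10}N)$ suffices.

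\smallskip
\emph{Sampling.} Put each $x$ in $A$ independently with probability $f(x)$. One element changes $P_A(d)$ by at most $4$. By the Azuma--Hoeffding inequality, with positive probability $|A|$ and all the $P_A(d)$ are within $N^{2/3}$ of their means. Adding $O(N^{2/3})$ elements makes $|A|\ge\alpha N$, and leaves $P_A(d)\le(\alpha^4-\rho/2)N$ for all $d\ge N/T$.
\end{proof}

\section{Popular differences over finite fields}\label{sec:ff}

Throughout this section $e_p(t)=e(t/p)$.

\subsection{The upper bound for matrix patterns}

\begin{proof}[Proof of Theorem~\ref{thm:ff-upper}]
Let $G=(\F_p^n)^k$ and $J=M_2M_1^{-1}$. After reparametrizing $d$, the pattern is $(t_0,\dots,t_3)=(0,I,J,I+J)$. In place of local quadratic phases we use $e_p(\frac12x^\TT Hx+\gamma\cdot x)$, where $H$ is symmetric and is viewed as a $k\times k$ array of $n\times n$ blocks. Theorem~\ref{thm:inverse} holds for these phases with $C=C(p)$; see \cite[Theorem~2.3]{GT08} and the remarks following it. The proofs of Lemma~\ref{lem:vn} and Theorem~\ref{thm:regularity} are then unchanged. It remains to supply substitutes for Theorem~\ref{thm:counting} and \eqref{eq:relation}.

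\smallskip
\emph{Counting.} Given $M$ phases, let $\mc H$ be the span of the blocks of their matrices $H_i$. It has dimension at most $k^2M$ and is closed under transposition. For $W\le\mc H$, let $U_0\le\F_p^n$ be the common kernel of the matrices in $W$ and of the $kM$ components of the linear parts $\gamma_i$. Start with $W=0$. While some $B\in\mc H\setminus W$ has rank less than $2\log_p(1/\delta)$ as a bilinear form on $U_0$, adjoin $B$ and $B^\TT$ to $W$. Each step takes the codimension of $U_0$ from $c$ to at most $5c+4\log_p(1/\delta)$. So at the end $U=U_0^k$ has density at least $1/\Exp(M/\delta)$.

Let the label $v_i$ be the image of $H_i$ in $(\mc H/W)^{k\times k}$. Transposition is well defined on this space and fixes the labels. For $d\in U$ and $m_\nu\in\F_p^{k\times k}$,
\[\prod_\nu\omega_{i_\nu}(x+m_\nu d)=e_p\big(x^\TT H'd+\tfrac12d^\TT H''d\big)\prod_\nu\omega_{i_\nu}(x),\]
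where $H'=\sum_\nu H_{i_\nu}m_\nu$ and $H''=\sum_\nu m_\nu^\TT H_{i_\nu}m_\nu$. If all blocks of $H'$ and $H''$ lie in $W$, the extra phase is trivial. Otherwise one of the two has rank at least $2\log_p(1/\delta)$ on $U$. The average over $d$ then has $L^1$-norm at most $\delta$, by the Gauss sum bound in the case of $H''$, and by Parseval on each coset of $U$ in the case of $H'$. This is Theorem~\ref{thm:counting} with the conditions $\sum v_{i_\nu}m_\nu=\sum m_\nu^\TT v_{i_\nu}m_\nu=0$.

\smallskip
\emph{The linear constraints.} The terms which survive in $\mc D_i$ now correspond to symmetric arrays $\chi_0,\dots,\chi_3$ with
\[\sum_i\chi_i=0,\qquad\sum_i\chi_it_i=0,\qquad\sum_it_i^\TT\chi_it_i=0.\]
This system is solved in \cite[Lemma~4.7]{BSST22}, and we include a short derivation. Let $\mathsf L$ and $\mathsf R$ be the commuting operators $\chi\mapsto J^\TT\chi$ and $\chi\mapsto\chi J$. The spectral condition makes $\mathsf L+\mathsf R$ invertible. Put $\chi=(\chi_2+\chi_3)/2$. The second equation and its transpose give $\chi_1+\chi_3=-2\mathsf R\chi=-2\mathsf L\chi$. The third then gives
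\[(\mathsf L+\mathsf R)\chi_3=2\mathsf R(1-\mathsf L)\chi=(\mathsf L+\mathsf R)(1-\mathsf R)\chi.\]
So $\chi_3=(1-\mathsf R)\chi$, and the solutions are
\[\big(\chi(J-I),\ -\chi(J+I),\ \chi(J+I),\ -\chi(J-I)\big)\]
with $\chi$ ranging over a subspace.

As $J\pm I$ are invertible, the proof of Proposition~\ref{prop:stable} applies with $q'\chi$ and $q\chi$ replaced by $\chi(J-I)$ and $\chi(J+I)$. As in the proof of Theorem~\ref{thm:upper}, we obtain $\Lambda_U(1_A)\ge\alpha^4-O(\epsilon)$ for a subspace $U$ of index at most $\tower(O(1/\epsilon))$. The difference $d=0$ contributes at most $1/|U|\le\epsilon$.
\end{proof}

\subsection{The lower bound for progressions}
Now let $p\ge5$ and $t_i=i$. A wave is a function $g\colon\F_p^k\times\F_p^r\to\R$ with $\E_yg(u,y)=0$ for all $u$. Its profile is defined as before, and \eqref{eq:profile} still holds. Lemma~\ref{lem:corrector} does not carry over to $p=5$, where the ratios $-2$ and $3$ coincide. We use symmetry in its place.

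\begin{lemma}\label{lem:ff-wave}
There are $k,r=O(1)$, a wave $g$, and a function $\psi\colon\F_p^k\to[0,\infty)$ with $\psi(e_1)>0$, such that $\Delta_{\eta g}(v,w)=-\eta^4\psi(v)$ for all $\eta,v,w$.
\end{lemma}
\begin{proof}
Write $\cs(t)=e_p(t)+e_p(-t)$, $\kappa=(1,-3,3,-1)$, and $\varepsilon=(-1,1,1,1)$. The solutions of $\sigma_0(\xi)=\sigma_1(\xi)=0$ are
\begin{equation}\label{eq:ff-solutions}
\xi=(\xi_0,\ \xi_3-2\xi_0,\ \xi_0-2\xi_3,\ \xi_3),
\end{equation}
and any two entries of a solution span all four.

Call $\gamma\colon\F_p^r\to\R$ \emph{admissible} if its Fourier support avoids $0$ and meets each line through $0$ in at most one pair $\pm\xi$. Its profile is a function of $w$ alone. This profile has no cubic terms because $2\neq\pm1$, and it has mean zero because $3\neq\pm1$. In particular it is homogeneous of degree four in $\gamma$, so the finite sums of such profiles form a convex cone $\mc C$. For $m\neq0$, the admissible function $\cs(m\cdot y)$ has profile $\cs(4m\cdot w)$. Hence $\cs(m\cdot w)\in\mc C$ for all $m\neq0$.

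We claim that $-\cs(m\cdot w)\in\mc C$ as well. Let $\zeta$ be the solution \eqref{eq:ff-solutions} in $\F_p^2$ with $\zeta_0=(1,0)$ and $\zeta_3=(0,1)$. Its entries are pairwise linearly independent, so
\[\gamma(y',y'')=\sum_{i=0}^3\varepsilon_i\cs(\zeta_i\cdot y'+\kappa_i\,y''\cdot y'')\qquad(y'\in\F_p^2,\ y''\in\F_p^{r-2})\]
is admissible. Expand $\Delta_\gamma(0)=\E_{y,z}\prod_i\gamma(y+iz)$ into $8^4$ terms. Averaging over the first two coordinates leaves two kinds of term. The first kind uses a single index $i$, with signs $\pm(1,-1,-1,1)$. The second kind uses each index once, and so has coefficient $-1$. In each term the average over the other coordinates equals $1$ if the quadratic phase vanishes identically, and otherwise has modulus at most $p^{-(r-2)/2}$. The phase never vanishes for the first kind, and by the choice of $\kappa$ it does vanish for some term of the second kind. So $\Delta_\gamma(0)<0$ if $r$ is a large constant.

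The sum of the profiles of $\gamma\circ\Gamma$ over $\Gamma\in\mathrm{GL}_r(\F_p)$ has mean zero, is constant on $w\neq0$, and is negative at $0$. It is therefore a negative multiple of $\sum_{m\neq0}\cs(m\cdot w)$. Adding back the unwanted frequencies proves the claim.

Now set $g(ie_1,y)=\varepsilon_i\cs(\kappa_iy_1)$ for $0\le i\le3$. By the claim, for some $k$ there are admissible functions $g(e_2,\cdot),\dots,g(e_k,\cdot)$ whose profiles cancel the sum of the profiles of these four. Set $g(u,\cdot)=0$ for all other $u$. Then $\Delta_{\eta g}(0,w)=0$.

For $v\neq0$, a nonzero term of the profile involves at least three distinct collinear points $u$ of the support. These must lie in $\{0,e_1,2e_1,3e_1\}$. Listed in that order, their frequencies satisfy \eqref{eq:ff-solutions} with $\xi_i\in\{0,\pm\kappa_i\}$, which forces $\xi=\pm\kappa$. Such a term is quartic, negative, and independent of $w$, and one occurs when $v=e_1$.
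\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ff-lower}]
Let $\ell=\log^*n$, $s_0=\lfloor n^{1/20}\rfloor$, and $s_{j+1}=\lceil12\log_ps_j\rceil$. Let $h$ be the first index with $s_h\le\ell^{1/10}$. Then $h\le3\ell$, and $s_h\to\infty$ with $n$. Write $\F_p^n=G'\times\mathbb K$ and $x=(x',x'')$, where $G'=\F_p^{s_0}$ and $\mathbb K$ is the field of order $p^{n-s_0}$. Choose subspaces
\[0=H_0<H_1<\dots<H_h<H_{h+1}=G',\]
with $H_j$ of codimension $s_j$ for $j\le h$.

\smallskip
\emph{The blocks.} Let $\eta>0$ be a small constant. For $j\in[h]$, the blocks of level $j$ are $\lfloor p^{s_j}/(3\ell)\rfloor\ge s_{j-1}^2/4$ cosets of $H_j$, with amplitude $\eta_I=\eta$. Choosing them in the order $j=h,\dots,1$, we can make all of them disjoint. Level $h+1$ consists of $s_h^2$ copies of $G'$, with amplitude $\eta_I=\eta/s_h^2$.

For each block $I$ of level $j$, choose a uniformly random linear map $\beta_I\colon G'\to\F_p^k$ which vanishes on $H_{j-1}$ and maps $H_j$ onto $\F_p^k$. If $d'\in H_j\setminus H_{j-1}$, then $\beta_Id'=e_1$ with probability at least $p^{-k}$. There are at most $p^{s_{j-1}}$ such $d'$ modulo $H_{j-1}$. By Hoeffding's inequality, we can fix the maps so that for every such $d'$, a proportion $\Omega(1)$ of the blocks of level $j$ have $\beta_Id'=e_1$.

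There are $o(n)$ blocks, so we can choose $\theta_{I,1},\dots,\theta_{I,r}\in\mathbb K$ for each of them, with all these elements linearly independent over $\F_p$. Let
\[f(x)=\alpha+\sum_I\eta_I1_I(x')\,g\big(\beta_Ix',\ (\operatorname{Tr}(\theta_{I,t}(x'')^2))_{t\in[r]}\big).\]
Then $f=\alpha+O(\eta)$ pointwise, and Gauss sums give $\E f=\alpha+O(p^{-n/3})$.

\smallskip
\emph{Differences with $d',d''\neq0$.} Fix $x'$ and expand $g$ in its second variable. Each term of the pattern count has phase $\operatorname{Tr}\sum_i\vartheta_i(x''+id'')^2$ for some $\vartheta\in\mathbb K^4$. Its average over $x''$ has modulus $|\mathbb K|^{-1/2}$ if $\sigma_0(\vartheta)\neq0$, and vanishes if $\sigma_0(\vartheta)=0\neq\sigma_1(\vartheta)$. In the remaining terms, linear independence shows that the frequencies from each block separately satisfy $\sigma_0=\sigma_1=0$. So a block which appears does so at least three times. It is then the only block in the term, and it contains the whole progression $x'+id'$. Hence
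\[\E_x\prod_if(x+id)=\alpha^4-\sum_{I:I+d'=I}\eta_I^4\frac{|I|}{|G'|}\psi(\beta_Id')+O(p^{-n/3}).\]
If $d'\in H_j\setminus H_{j-1}$, then level $j$ contributes $\Omega(\eta^4/\ell)$ to the sum. For $j=h+1$ this holds because $s_h^6\le\ell$.

\smallskip
\emph{The remaining differences.} We handle these with random affine maps, following \cite[Section~6.3]{BSST22} and \cite{SSZ21}. Let $\varphi(t)=-\tau(\cs(t)+\cs(2t))$. For a small constant $\tau>0$ the cubic terms dominate, and
\[\E_{y,z\in\F_p}\prod_i(\alpha+\varphi(y+iz))=\alpha^4-c_1\qquad\text{with }c_1>0.\]
Take independent uniform affine maps $\lambda_{x''}\colon G'\to\F_p$ and $\lambda'_{x'}\colon\mathbb K\to\F_p$, and put
\[f^*(x)=f(x)+\varphi(\lambda_{x''}(x'))+\varphi(\lambda'_{x'}(x'')).\]
This function is $[0,1]$-valued if $\tau$ and $\eta$ are small. If $d',d''\neq0$, the eight added values along a progression are independent with mean zero, so the expected pattern density is unchanged. If exactly one of $d',d''$ is zero, the expected pattern density is $\alpha^4-c_1+O(\eta)$, which is at most $\alpha^4-c_1/2$ for small $\eta$.

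By the Azuma--Hoeffding inequality, each pattern density of $f^*$, and also its mean, is within $|G'|^{-1/3}$ of its expectation with probability $1-\exp(-\Omega(|G'|^{1/3}))=1-o(p^{-n})$. Fix $f^*$ for which all of these events hold. Sampling $A$ from $f^*$, as in the proof of Theorem~\ref{thm:lower}, completes the proof.
\end{proof}

\end{document}
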